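# Which saddle points does the annealed average count correctly?

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stationary points of a random function are usually counted by averaging their number over the disorder, although rare samples can dominate this average. For the mixed spherical models, a replica calculation has predicted a sufficient condition for the average to fail among saddles. We prove a necessary and sufficient one. At any energy and stability where the annealed complexity is positive, it equals the quenched complexity if and only if an explicit function of one overlap is nowhere positive. The proof plants a stationary point and solves the resulting inference problem, without a replica ansatz. It follows that the earlier condition is indeed sufficient, that it is not necessary for general mixtures, and that the annealed complexity is correct in every $3+4$ model wherever it is positive.

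---

Much of what is believed about glasses, inference problems and large ecosystems rests on counts of the stationary points of random functions in high dimension. The Kac–Rice formula gives the mean of such a count, and so its annealed complexity. A single sample is described by the quenched complexity, the mean of the logarithm. The two can differ, and the first is much easier to compute.

For the mixed spherical models, Kent-Dobias and Kurchan derived a replica expression for the quenched complexity [1], which was recently rederived under weaker assumptions [2]. Kent-Dobias used it to argue that the annealed count of saddles can fail even in models with a simple equilibrium [3]. He located the points on the line of zero complexity where a one-step replica symmetry breaking (1RSB) solution bifurcates from the annealed one, and found that they exist when a constant $G_f$ is positive. The rest of the transition line was continued numerically. That analysis assumes an ansatz and is local, so it cannot certify that any annealed count is right.

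Rigorous results, reviewed in [4], cover other ground. Moment methods confirm the annealed count in pure models at low energy [5, 6], and at all energies when the degree is at least 32 [7]. In mixed models they confirm it near the ground state of nearly pure models [8], for local optima of given radial derivative and unconstrained energy [9], and at 1RSB ground states [10]. The count is known to fail when it predicts stationary points beyond the ground state [10, 11]. To our knowledge, no earlier result decides the question for saddles of given energy and extensive index in a mixed model.

In this paper we decide it for all such saddles, in every finite mixture of degrees three and higher. We state the results first and prove them in the appendices.

We consider centered Gaussian functions on the sphere $|\sigma|^2=N$ with
$$
\mathbb E\,H(\sigma)H(\sigma')=Nf\Big(\frac{\sigma\cdot\sigma'}N\Big),\qquad f(q)=\sum_{p\ge3}\gamma_p^2q^p ,
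$$
where $f$ is a polynomial with at least two terms. A $3+s$ model has only the degrees $3$ and $s$. As in [3], $f$ and its derivatives are evaluated at $1$ when no argument is shown.

A stationary point has an energy density $E=H/N$ and a stability $\mu=-\sigma\cdot\nabla H/N$. The spectrum of its Hessian is a semicircle of radius $\mu_{\rm m}=2\sqrt{f''}$ centered at $\mu$, so the saddles of extensive index have $|\mu|<\mu_{\rm m}$. Let $\mathcal N_\delta$ count the stationary points whose energy and stability are both within $\delta$ of $(E,\mu)$. The quenched complexity is
$$
\Sigma=\lim_{\delta\to0}\limsup_{N\to\infty}\tfrac1N\,\mathbb E\log(1+\mathcal N_\delta),
$$
and the annealed complexity $\Sigma_{\rm a}$ is the same limit of $\frac1N\log\mathbb E\mathcal N_\delta$. Define
$$
\phi(q)=\sum_p\gamma_p^2(\alpha_0+\alpha_1p)q^p,\qquad \xi(q)=\sum_p\gamma_p^2(\alpha_0+\alpha_1p)^2q^p ,
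$$
where $\alpha_0,\alpha_1$ solve the linear equations $\phi(1)=E$ and $\phi'(1)=-\mu$. With $L=\log(f''/f')$, the known annealed complexity [8, 12] can be written
$$
\Sigma_{\rm a}=\frac12\Big\{L-\xi(1)+\min_{k\ge0}\Big[\log(1+k)+\frac{\mu^2}{(2+k)f''}\Big]\Big\}. \tag{1}
$$
For saddles the minimum is at $k=0$.

Our criterion uses the potential $\Psi(q)=\frac12[K(q)-\Lambda(q)]$, where
$$
K(q)=\xi(q)-\frac{\phi'(q)^2}{f''(q)+\dfrac{f'(1)-f'(q)}{1-q}},\qquad
\Lambda(q)=J(q)-J\Big(\frac{f'(q)}{f'(1)}\Big), \tag{2}
$$
and $J(y)=-\log(1-y)-y$. Both functions extend smoothly to $[0,1]$. The first is a quadratic form in $(E,\mu)$. The second depends only on the model, is positive on $(0,1]$, behaves as $q^2/2$ near zero, and has $\Lambda(1)=L$. Comparison with (1) gives $\Psi(1)\le-\Sigma_{\rm a}$, with equality for saddles.

**Theorem 1.**

*(a) If $\Sigma_{\rm a}>0$ and $\Psi\le0$ on $[0,1]$, then $\mathbb P(\mathcal N_\delta\ge e^{N(\Sigma_{\rm a}-\epsilon)})\to1$ for all $\delta,\epsilon>0$.*

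*(b) If $\Psi(q)>0$ for some $q$, there are $c,\delta>0$ such that $\mathbb P(\mathcal N_\delta\ge e^{N(\Sigma_{\rm a}-c)})\le e^{-cN}$ for large $N$.*

*Wherever $\Sigma_{\rm a}>0$, it follows that $\Sigma=\Sigma_{\rm a}$ if and only if $\Psi\le0$ on $[0,1]$.*

The annealed average describes a landscape in which a stationary point has been planted. It is typical when planting makes little difference to the law of the landscape, an idea we take from random constraint satisfaction [13, 14]. We add a little noise to the planted landscape and compute its relative entropy with respect to the original one. Per dimension, this tends to $\max(\max\Psi,-\Sigma_{\rm a})$ as the noise is removed. The computation follows the Hamilton–Jacobi approach to inference [15, 16]. The usual convexity inputs to that approach are not available here, and we recover joint convexity from the equation itself.

Formally, the action of [3] expands about its Parisi parameter $x=1$ as $\Sigma_{\rm a}-(1-x)\Psi(q_1)+\cdots$. The bifurcation found there therefore probes only the slope $\Psi'(1)$. Its condition is $G_f>0$, where
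$$
G_f=f'L\big[3y_f(f''-f')f'''-2(f'-2f)f''w_f\big]-2(f''-f')u_fw_f-2L^2f'^2f''v_f
$$
and
$$
\begin{aligned}
u_f&=f(f'+f'')-f'^2, & v_f&=f'(f''+f''')-f''^2,\\
w_f&=2f''(f''-f')+f'f''', & y_f&=f'(f'-f)+f''f .
\end{aligned}
$$

**Theorem 2.**

*(a) If $G_f>0$, there is an open set of $(E,\mu)$ with $|\mu|<\mu_{\rm m}$ and $\Sigma_{\rm a}>0$ that contains no stationary point, with probability exponentially close to one. An example is $f(q)=q^3+q^5$.*

*(b) For large $S$, the model $f(q)=q^3+q^5+S^{-5/2}q^S$ has $G_f<0$, and yet it has saddles with $\Sigma_{\rm a}>0$ and $\Sigma<\Sigma_{\rm a}$.*

*(c) In every $3+4$ model, $\Sigma=\Sigma_{\rm a}$ wherever $\Sigma_{\rm a}>0$.*

Part (a) proves the failure of the annealed count predicted in [3]. In the example $f''(q)^{-1/2}$ is convex, so the equilibrium is at most 1RSB at every temperature [3]. Part (b) shows that the bifurcation can miss the failure altogether.

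Part (c) bears on dynamics. The $3+4$ model is the standard example in which gradient descent does not settle at the threshold energy [12], and its annealed complexity underlies the study of how its stationary points are arranged [17]. That this complexity is correct was suggested in [3] and is now proved. The behavior of gradient descent in this model cannot be blamed on a miscount.

We have reduced the validity of the annealed complexity to the sign of one elementary function. We have not computed the quenched complexity where the two differ, so it remains to be seen where the 1RSB value of [1, 3] is exact. We also have not determined whether $G_f>0$ is necessary within the $3+s$ family for $s\ge5$.

## Appendix A. The Kac–Rice setting

Rescaling $H$ changes neither $\Psi$ nor $\Sigma_{\rm a}$, so in Appendices A–C we set $f'(1)=1$. Write $H(\sqrt Nx)=\sqrt Nh(x)$ for unit vectors $x$. Then $h(x)=g\cdot k_x$, where $k_x=\bigoplus_p\gamma_px^{\otimes p}$ and $g$ is a standard Gaussian vector with law $Q$.

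Let $A_xg$ be the spherical gradient of $h$, let $\sqrt NM_x$ be its spherical Hessian, and let $e(x)$ be the pair of energy and stability at $x$. Let $P_x$ project on $x^\perp$. Then $\Pi_x=A_x^*A_x$ is an orthogonal projector. Let $\Pi^0_x$ project on the plane spanned by $k_x$ and its radial derivative. This plane is orthogonal to the range of $\Pi_x$ and contains
$$
v_x=\sqrt N\bigoplus_p\gamma_p(\alpha_0+\alpha_1p)x^{\otimes p}.
$$
For $q=x\cdot x'$ and $a\perp x'$, differentiating the covariance gives
$$
\begin{gathered}
v_x\cdot v_{x'}=N\xi(q),\qquad A_xv_{x'}=\sqrt N\phi'(q)P_xx',\\
A_xA_{x'}^*a=P_x\big[f'(q)a+f''(q)(a\cdot x)x'\big].
\end{gathered}\tag{3}
$$

We use the following standard facts [8, 11].

1. The variables $e(x)$, $A_xg$ and $M_x-\mu(x)I$ are independent. The first has density proportional to $Ne^{-N\xi(1)/2}$. The last is a GOE matrix with off-diagonal variance $f''/N$. Given $A_xg=0$ and $e(x)=e$, the law of $g$ is $P_x^e=\mathsf N(v_x,\,I-\Pi_x-\Pi_x^0)$, with $v_x$ computed at $e$.

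2. For measurable weights $\omega\ge0$ and the uniform probability $dx$,
$$
\mathbb E\sum_{x:A_xg=0}\omega(x,g)=c_N\int dx\;\mathbb E\big[\omega\,|\det M_x|\ \big|\ A_xg=0\big],\qquad c_N=e^{N/2+o(N)} .
$$
This is the coarea formula. It applies likewise to pairs of points, and to conditioned fields, wherever the gradients have a density.

3. Let $D$ be the integral of $\log|\lambda|$ against the semicircle centered at $\mu$. Then
$$
\Sigma_{\rm a}=\tfrac12-\tfrac12\xi(1)+D,\qquad D\le\tfrac12\log f''-\tfrac12+\frac{\mu^2}{4f''}. \tag{4}
$$
Given $\mu(x)=\mu$, and locally uniformly in $\mu$, we have $\frac1N\log|\det M_x|\to D$ in probability and $\mathbb E\det M_x^2\le e^{2ND+o(N)}$. The first follows from the semicircle law and the boundedness of the mean spectral density [18]. The second follows from Gaussian concentration after truncating the logarithm.

4. Almost surely all stationary points are nondegenerate, and by Bézout's theorem there are at most $C^N$ of them. The seminorm $\|g\|_*=\sup_x|A_xg|$ is 1-Lipschitz and has mean $O(\sqrt N)$.

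Fact 4 and Markov's inequality give the last sentence of Theorem 1 from its parts (a) and (b).

## Appendix B. The softly planted model

Fix $(E,\mu)$. For $\theta\in[0,1)$ and $\tau,t\ge0$, draw $x_0$ uniformly, and then draw
$$
g\sim\mathsf N(\sqrt\tau\,v_{x_0},\ I-\theta\Pi_{x_0}),\qquad Y_t=\sqrt N\,t\,x_0+B_t ,
$$
where $B$ is an independent Brownian motion in $\mathbb R^N$. Put $\beta=\theta/(1-\theta)$. Relative to $Q$ and Wiener measure, $(g,Y)$ has the density
$$
Z=\int\frac{dx}{(1-\theta)^{(N-1)/2}}\exp\Big(-\frac\beta2|A_xg|^2+\sqrt\tau\,v_x\cdot g-\frac{N\tau}2\xi(1)+\sqrt Nx\cdot Y_t-\frac{Nt}2\Big).
$$
In this appendix $\mathbb E$ refers to the planted law. The relative entropy per dimension is $F_N=\frac1N\mathbb E\log Z$.

**Proposition 3.** *$F_N(\theta,\tau,t)$ converges to*
$$
F=\max_{0\le q<1}\Big[\Psi_\theta^0(q)+\frac\tau2K_\theta(q)+\frac t2q\Big], \tag{5}
$$
*where*
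$$
\Psi^0_\theta(q)=\frac{J(\theta f'(q))-J(q)}2,\qquad K_\theta(q)=\xi(q)-\frac{\theta(1-q)\phi'(q)^2}{1-\theta f'(q)+\theta(1-q)f''(q)} .
$$

Let $x_1,x_2,\dots$ be independent draws from the posterior of $x_0$, which has mean $m_t$ and covariance $C_t$. Given $(g,Y)$, the points $x_0,x_1,\dots$ are exchangeable. Put
$$
q_{jk}=x_j\cdot x_k,\quad a_j=A_{x_j}g/\sqrt N,\quad r_{jk}=x_j\cdot a_k,\quad u_j=\sqrt\tau\,v_{x_j}-\beta\sqrt NA_{x_j}^*a_j .
$$
Given $x_0$, the vector $a_0$ is centered Gaussian with covariance $(1-\theta)P_{x_0}/N$. By exchangeability, every $|a_j|$ has bounded moments.

The gradient $\nabla_g\log Z$ is the posterior mean of $u_1$, so its mean square is $O(N)$. The Gaussian Poincaré inequality and rotation invariance then give
$$
\operatorname{Var}\log Z=O(N). \tag{6}
$$
The derivatives of the relative entropy are
$$
\partial_tF_N=\tfrac12\mathbb E|m_t|^2,\qquad
\partial_{\sqrt\tau}F_N=\frac{\mathbb E\,v_{x_0}\cdot u_1}N,\qquad
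\partial_\theta F_N\big|_{\tau=0}=\frac{\mathbb E\,u_1\cdot u_2}{2\theta N}. \tag{7}
$$
The last is de Bruijn's identity, since at $\tau=0$ lowering $\theta$ runs an Ornstein–Uhlenbeck flow on $g$. All three are locally bounded, uniformly in $N$. Since $m_t$ is a martingale, $F_N$ is convex in $t$. It suffices to identify a subsequential limit $F$, first on the plane $\tau=0$ and then on each plane of fixed $\theta$.

**Concentration of the overlap.** Differentiability is known to imply concentration in related models [19], and we give a direct argument. For $t'>t$,
$$
\mathbb E\|C_t\|_{\rm op}\le\mathbb E|m_{t'}|^2-\mathbb E|m_t|^2+\frac1{N(t'-t)} . \tag{8}
$$
To see this, let $n$ be a top unit eigenvector of $C_t$. The increment $Y_{t'}-Y_t$ estimates $n\cdot x_0$ with mean square error $1/N(t'-t)$, which therefore bounds $\mathbb E\,n\cdot C_{t'}n$. Also $\mathbb E\,n\cdot(C_t-C_{t'})n\le\mathbb E|m_{t'}-m_t|^2$, and (8) follows.

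Suppose $F$ is differentiable in $t$ at some $t>0$, and put $q=2\partial_tF$. By convexity, $\mathbb E|m_t|^2\to q$, and $\mathbb E|m_{t'}-m_t|^2$ vanishes as $N\to\infty$ and then $t'\downarrow t$. Hence $\mathbb E\|C_t\|_{\rm op}\to0$. Itô's formula gives
$$
\frac1N\log\frac{Z_{t'}}{Z_t}=\frac12\int_t^{t'}|m_s|^2ds+O_{L^2}(N^{-1/2}).
$$
The left side concentrates by (6), so $|m_t|^2\to q$ in probability. The posterior variance of $q_{12}$ is at most $3\|C_t\|_{\rm op}$. Thus for $j\ne k$,
$$
q_{jk}\simeq q,\qquad r_{jk}\simeq r_k:=m_t\cdot a_k , \tag{9}
$$
where $\simeq$ means that the difference vanishes in every $L^p$ with $p<\infty$.

**The Hamilton–Jacobi equations.** We stay at such a point, and a subscript $q$ denotes evaluation at $q$. By (3),
$$
U_k:=\frac{A_{x_0}u_k}{\sqrt N}=P_{x_0}\Big[\big(\sqrt\tau\phi'(q_{0k})-\beta f''(q_{0k})r_{0k}\big)x_k-\beta f'(q_{0k})a_k\Big].
$$
For a vector $V$ depending on $(g,x_0,x_1)$, Gaussian integration by parts in $a_0$ gives
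$$
\mathbb E\,a_0\cdot V=(1-\theta)\,\mathbb E\Big[V\cdot(U_1-U_2)+N^{-1/2}\operatorname{tr}(\nabla_gV\,A_{x_0}^*)\Big]. \tag{10}
$$
Using (9) and $r_{11}=0$,
$$
x_1\cdot(U_1-U_2)\simeq\sqrt\tau(1-q)\phi'_q+\beta\big[qf'_q-(1-q^2)f''_q\big]r_1+\beta(1-q)\big[f'_q+qf''_q\big]r_2 .
$$
The coefficients of $r_1$ and $r_2$ add up to $\beta\chi$, where $\chi=f_q'-(1-q)f''_q\le1$. We apply (10) three times.

* The choice $V=x_1$ gives $(1-\theta\chi)\,\mathbb Er_0=(1-\theta)\sqrt\tau(1-q)\phi'_q+o(1)$.
* At $\tau=0$, the choice $V=r_{10}x_1$ gives $\mathbb Er_0^2=\theta\chi\,\mathbb Er_0r_1+o(1)$. Since $0\le\mathbb Er_0r_1\le\mathbb Er_0^2$, every $r_{jk}\simeq0$.
* At $\tau=0$, the choice $V=a_1$ then gives $d=(1-\theta)f'_q-\theta f'_q(1-\theta-d)+o(1)$ for $d=\mathbb E\,a_0\cdot a_1$. Thus $d\to(1-\theta)^2f'_q/(1-\theta f'_q)$.

By (3), the last two derivatives in (7) are $\sqrt\tau\xi_q-\beta\phi'_q\mathbb Er_0+o(1)$ and $\beta^2f'_qd/2\theta+o(1)$. Dominated convergence shows that, almost everywhere on the respective planes,
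$$
\partial_\tau F=\tfrac12K_\theta(q),\qquad
\partial_\theta F\big|_{\tau=0}=\frac{\theta f'(q)^2}{2(1-\theta f'(q))},\qquad q=2\partial_tF\in[0,1]. \tag{11}
$$

**The solution at $\tau=0$.** Laplace's method gives $F(0,0,t)=\frac12[t-\log(1+t)]$, in agreement with (5). Let $\bar F$ be the right side of (5) at $\tau=0$. It is convex in $t$, and by the envelope theorem it solves the second equation of (11) almost everywhere.

The right side of that equation is increasing and convex in $q$. The difference $U=F-\bar F$ therefore obeys $\partial_\theta U=b\,\partial_tU$, with $b$ nondecreasing in $t$ and $0\le b\le C$ for $\theta$ bounded away from $1$. Integration by parts gives
$$
\frac d{d\theta}\int_0^{T-C\theta}|U|\,dt\le-\int|U|\,d_tb\le0
$$
for every $T$. Hence $F=\bar F$ at $\tau=0$.

We also need that $\Psi_\theta^0$ is strictly concave. Write $\rho=\theta f'(q)=\theta\sum_nc_nq^n$, where $\sum_n c_n=1$. By Cauchy–Schwarz and $\rho\le q$,
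$$
\frac{\rho'^2}{1-\rho}+\rho\rho''\le\theta\sum_nc_n\Big[\frac{n^2q^{2n-2}}{1-q^n}+n(n-1)q^{n-1}\Big]
\le\theta\sum_nc_n\frac{1-q^n}{(1-q)^2}<\frac{1-\rho}{(1-q)^2}.
$$
The middle step uses $nq^{n-1}-(n-1)q^n\le1$ and $n^2q^{n-1}\le(1+\dots+q^{n-1})^2$. Dividing by $1-\rho$ shows $(\Psi^0_\theta)''<0$.

The slope of $\Psi_\theta^0$ thus falls from $0$ to $-\infty$. It follows that $F(\theta,0,\cdot)$ is differentiable, that $2\partial_tF(\theta,0,\cdot)$ takes every value in $(0,1)$, and that
$$
\inf_{t\ge0}\big[F(\theta,0,t)-tq/2\big]=\Psi^0_\theta(q). \tag{12}
$$
At $q=1$ both sides are $-\infty$.

**The solution at $\tau>0$.** Fix $\theta$. We do not know that $K_\theta$ is convex. However, $q=2\partial_tF$ is monotone in $t$, and $\partial_\tau q=\partial_tK_\theta(q)$ as distributions. Both derivatives of $q$ are therefore measures, so $q$ has locally bounded variation in $(\tau,t)$.

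Vol'pert's chain rule [20, Theorem 3.96] states that for a scalar function $q$ of bounded variation and a $C^1$ function $K_\theta$, one has $\nabla K_\theta(q)=\zeta\,\nabla q$ as measures. Here $\zeta$ is a scalar Borel function, equal to $K_\theta'(q)$ away from jumps and to the difference quotient on them. It gives $\partial_\tau q=\zeta\,\partial_tq$ and $\partial_\tau K_\theta(q)=\zeta^2\partial_tq$, so
$$
2\operatorname{Hess}F=\begin{pmatrix}\zeta^2&\zeta\\ \zeta&1\end{pmatrix}\partial_tq\succeq0 .
$$
Thus $F$ is jointly convex in $(\tau,t)$. The rest is the convex selection argument of [16], which is short in one dimension.

At almost every $(\tau,t)$, the tangent plane to $F$ has slopes $(K_\theta(q)/2,\,q/2)$. It lies below $F$ on the line $\tau=0$, so by (12) its value at the origin is at most $\Psi_\theta^0(q)$. This proves "$\le$" in (5).

Conversely, fix $q_0\in(0,1)$ and choose $t_0$ with $2\partial_tF(\theta,0,t_0)=q_0$. Tangent planes at points tending to $(0,t_0)$ converge to the plane $\Psi_\theta^0(q_0)+\tau K_\theta(q_0)/2+tq_0/2$. This plane therefore lies below $F$, which proves "$\ge$". ∎

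**Removing the noise.** Put $k=(1-\theta)/[\theta(1-f'(q))]$ and $b(q)=(1-f'(q))/(1-q)$. At $\tau=\theta$, twice the bracket in (5) equals
$$
-\log[\theta b(q)(1+k)]+q-\theta f'(q)+\theta\xi(q)-\frac{\theta\phi'(q)^2}{f''(q)+(1+k)b(q)}+tq .
$$
Let $\theta\to1$. If $q$ stays away from $1$, then $k\to0$ and this tends to $2\Psi(q)+tq$. If $q\to1$, then $k$ can have any limit in $[0,\infty]$, and by (1) the best choice gives $t-2\Sigma_{\rm a}$. Therefore
$$
\lim_{\theta\to1}F(\theta,\theta,t)=\Phi(t):=\max\Big\{\max_{0\le q\le1}\big[\Psi(q)+tq/2\big],\ t/2-\Sigma_{\rm a}\Big\}. \tag{13}
$$

## Appendix C. Proof of Theorem 1

Let $g'=\sqrt\theta\,g+\sqrt{1-\theta}\,\tilde g$, where $\tilde g$ is an independent standard Gaussian vector. If $g\sim P_x^e$, then $g'\sim\mathsf N(\sqrt\theta v_x,\,I-\theta\Pi_x-\theta\Pi_x^0)$. This differs from the soft law with $\tau=\theta$ and $x_0=x$ only in the two-dimensional range of $\Pi^0_x$. If $e$ is within $\delta$ of $(E,\mu)$, a Gaussian integral shows that the density $R$ of the first law relative to the second satisfies
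$$
\mathbb E_{\rm soft}R^2\le(1-\theta^2)^{-1}e^{CN\delta^2}. \tag{14}
$$

**Part (b).** By (13), choose $\theta$ with $F(\theta,\theta,0)=2c_0>0$, and let $\mathcal T=\{\log Z(g')\le c_0N\}$ with $\tau=\theta$ and $t=0$. In the original model $g'$ is standard and $Z$ has mean one, so $\mathbb P(\mathcal T^c)\le e^{-c_0N}$.

We have $|\nabla\log Z|\le C\sqrt N+\beta\|g\|_*$. Thus $\log Z$ is $O(\sqrt N)$-Lipschitz on the convex set $\{\|g\|_*\le C\sqrt N\}$. For large $C$, the complement of this set has probability at most $e^{-N}$ under the soft law. Gaussian concentration for a Lipschitz extension, with (6) and Proposition 3, shows that $\mathcal T$ has exponentially small probability under the soft law.

By (14) and Cauchy–Schwarz, for small $\delta$ the event $\mathcal T$ has probability at most $e^{-4c_1N}$ when $g\sim P_x^e$, with $c_1>0$ independent of $\delta$. The Kac–Rice formula, Cauchy–Schwarz and Fact 3 now give, for small $\delta$,
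$$
\mathbb E[\mathcal N_\delta1_{\mathcal T}]\le e^{N(\Sigma_{\rm a}-c_1)} .
$$
Markov's inequality proves (b) with $c=\frac13\min(c_0,c_1)$.

**Part (a).** Multiplying $(E,\mu)$ by $\lambda<1$ replaces $\Psi$ by $\lambda^2\Psi-\frac12(1-\lambda^2)\Lambda$. For $\lambda$ near one, the new point is inside the window and has almost the same $\Sigma_{\rm a}$. We may therefore assume $\Psi(q)\le-cq^2$. Since $\Sigma_{\rm a}>0$, (13) then gives
$$
\Phi(t)\le Ct^2\quad\text{for small }t. \tag{15}
$$

*A weighted count.* Call a stationary point $x$ good if

* $e(x)$ is within $1/N$ of $(E,\mu)$;
* $\big|\frac1N\log|\det M_x|-D\big|\le\epsilon_N$;
* no other stationary point lies within angle $e^{-N^2}$ of $x$.

If $\epsilon_N\to0$ slowly enough, the second condition holds with probability $1-o(1)$ under $P_x^e$, uniformly in the window. So does the third, by Taylor's theorem. Indeed $\|M_x\|\le C$ with high probability, so the smallest singular value of $M_x$ is at least $e^{-CN}$, while the third derivatives of $h$ are bounded by a power of $N$.

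We weight the points so as to cancel the Kac–Rice determinant:
$$
X=\sum_{x\ \rm good}|\det M_x|^{-1},\qquad W=X/\mathbb EX .
$$
By (4), $\mathbb EX=e^{N(\Sigma_{\rm a}-D)+o(N)}$. Since $\mathcal N_\delta\ge e^{N(D-\epsilon_N)}X$, it suffices to prove $\mathbb P(W\ge\frac12)\to1$.

Define a law $\hat P$ by drawing $g$ from $W\,dQ$, and then a good point $x_0$ with probability proportional to its weight. By the Kac–Rice formula, $\hat P$ is a mixture of the laws $P_{x_0}^e$ over uniform $x_0$ and $e$ in the window, conditioned on an event of probability $1-o(1)$. Generate $Y$ and $g'$ from $(x_0,g)$ as before. Let $N\hat F_N(t)$ and $N\hat F_N^\theta(t)$ be the relative entropies of $(g,Y_t)$ and $(g',Y_t)$ with respect to $Q$ and Wiener measure.

*Comparison with the soft model.* By (14) with $\delta=1/N$, the law of $(g',Y)$ has a density bounded in $L^2$ relative to the soft law. Their relative entropy is therefore $O(1)$, and by (6) their means of $\log Z$ differ by $O(\sqrt N)$. Hence $\hat F_N^\theta(t)\to F(\theta,\theta,t)$.

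By the chain rule, $N(\hat F_N-\hat F_N^\theta)(t)$ is the mean relative entropy of $\hat P(g\mid g',Y_{[0,t]})$ with respect to $Q(g\mid g')$. Relative entropy is convex, so this increases with $t$. For $T>t$,
$$
\hat F_N(t)\le\hat F_N^\theta(t)+\hat F_N(T)-\hat F_N^\theta(T). \tag{16}
$$

Bayes' formula gives
$$
N\hat F_N(T)=\tfrac12NT-\hat{\mathbb E}\log|\det M_{x_0}|-\log\mathbb EX+\mathsf h=N(T/2-\Sigma_{\rm a})+\mathsf h+o(N),
$$
where $\mathsf h$ is the Shannon entropy of $x_0$ given $(g,Y_T)$. Put $\vartheta_T=3/\sqrt T$. With probability $1-o(1)$, the angle between $x_0$ and $Y_T$ is below $\vartheta_T/2$. Let $n$ count the good points within angle $\vartheta_T$ of $x_0$. Bounding the exceptional event with Fact 4 and using Jensen's inequality gives $\mathsf h\le\log\hat{\mathbb E}n+o(N)$.

Under $P_{x_0}^e$, consider the gradient at a small angle $\vartheta$ from $x_0$.

* Its $N-2$ components transverse to the great circle are independent and centered, with variance $1-f'(\cos\vartheta)^2=f''\vartheta^2(1+O(\vartheta^2))$.
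* Its component along the circle is independent of these. It has mean $\sqrt N\vartheta(\mu+O(\vartheta)+O(1/N))$ and variance $2f''\vartheta^2(1+O(\vartheta))$, because to first order it is $\vartheta$ times a diagonal entry of the Hessian at $x_0$.

Points at this angle have volume element $|S^{N-2}|\sin^{N-2}\vartheta\,d\vartheta$, and good points have determinant at most $e^{N(D+\epsilon_N)}$. The Kac–Rice formula and (4) give
$$
\hat{\mathbb E}n\le1+e^{ND+o(N)}\int_{e^{-N^2}}^{\vartheta_T}\frac{d\vartheta}\vartheta\,
e^{N\left(\frac12-\frac12\log f''-\frac{\mu^2}{4f''}+C\vartheta\right)}\le e^{CN\vartheta_T+o(N)} .
$$
Thus $\limsup_N\hat F_N(T)\le T/2-\Sigma_{\rm a}+C\vartheta_T\le\Phi(T)+C\vartheta_T$. Letting $N\to\infty$, then $\theta\to1$, then $T\to\infty$ in (16) yields
$$
\limsup_N\hat F_N(t)\le\Phi(t). \tag{17}
$$

*Orthogonality.* Now let $m_t$ and $C_t$ refer to the posterior of $x_0$ given $(g,Y_t)$ under $\hat P$. As before, $\hat F_N$ is nonnegative and convex, with derivative $\frac12\hat{\mathbb E}|m_t|^2$. By (15) and (17), $\limsup_N\hat{\mathbb E}|m_t|^2\le Ct$ for small $t$.

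Inequality (8) holds for this posterior too. For two points drawn independently by weight from the same $g$, it gives
$$
\hat{\mathbb E}\,q_{12}^2\le\hat{\mathbb E}\|C_0+m_0m_0^{\mathsf T}\|_{\rm op}\le\hat{\mathbb E}|m_t|^2+\frac1{Nt}.
$$
Hence $\hat{\mathbb E}q_{12}^2\to0$. Fix a small $q_*>0$, and let $\pi(g)$ be the probability that two such draws have $|q_{12}|\le q_*$, with $\pi=0$ when $X=0$. Then $\mathbb E[W\pi]=\hat{\mathbb E}\pi\to1$.

*The second moment.* The variable $X^2\pi$ is the weighted count of good pairs with overlap $|q|\le q_*$. The weights cancel both determinants in the Kac–Rice formula for pairs. What remains is the joint density of $(e(x),A_xg)$ and $(e(x'),A_{x'}g)$ at zero gradients.

Since $f(q)=O(q^3)$, the cross-covariances between the two points are as follows.

* Among the values and radial derivatives of $h$ they are $O(q^3)$.
* Between those and the gradient components along the great circle they are $O(q^2)$.
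* Between the two components along the circle they are $O(q)$.
* Between matching transverse components they equal $f'(q)=O(q^2)$.

On the window, the joint density is therefore at most $(1+C|q|)e^{CN|q|^3}$ times the product of the marginals. The overlap of two uniform points has density proportional to $(1-q^2)^{(N-3)/2}$. For small $q_*$, the average of this factor over $|q|\le q_*$ tends to one.

It follows that $\mathbb E(W\pi)^2\le\mathbb E[W^2\pi]\le1+o(1)$. So $W\pi\to1$ in $L^2$, and $W\ge W\pi$ completes the proof. ∎

## Appendix D. Proof of Theorem 2

**Part (a).** We have $\Lambda'(1)=w_f/(2f'f'')$. Write
$$
K(q)=\min_z\Big\{\xi(q)+2z\phi'(q)+z^2\Big[f''(q)+\frac{f'(1)-f'(q)}{1-q}\Big]\Big\}.
$$
At $q=1$ the minimizer is $z=\mu/(2f'')$, so $K'(1)=\xi'(1)+2z\phi''(1)+\frac32z^2f'''$.

Under the probability weights $p\gamma_p^2/f'$, the variable $\alpha_0+\alpha_1p+(p-1)z$ has mean $-zf''/f'$ and variance $\eta^2v_f/f'^2$, where $\eta=\alpha_1+z$. Its second moment is $[\xi'(1)+2z\phi''(1)+z^2(f'''+f'')]/f'$. Therefore
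$$
\frac{K'(1)}{\Lambda'(1)}=\frac{\mu^2}{\mu_{\rm m}^2}+\frac{2f''v_f}{w_f}\eta^2 . \tag{18}
$$
In the same coordinates $(\mu,\eta)$,
$$
K(1)=\frac{u_f}{(f'+f'')f'^2}\Big[(f'+f'')\eta+\frac{(f''-f')\mu}{2f''}\Big]^2+\frac{(f''-f')\mu^2}{2f''(f'+f'')} .
$$
The eigenvalues $\ell_-\le\ell_+$ of this form relative to (18) satisfy
$$
\ell_-\ell_+=\frac{(f''-f')u_fw_f}{f'^2f''v_f},\qquad
\ell_-+\ell_+=\frac{2(f''-f')v_fy_f+(f'+f'')u_fw_f}{2f'^2f''v_f}.
$$
The identities $2v_f=3f'f'''-w_f$ and $(f'+f'')u_f-(f''-f')y_f=2f'f''(2f-f')$ then give
$$
G_f=-2f'^2f''v_f\,(L-\ell_-)(L-\ell_+).
$$

If $G_f>0$, then $\ell_+>L$, so some $(E,\mu)$ has $K(1)=L$ and $K'(1)<\Lambda'(1)$. By (18) this point has $|\mu|<\mu_{\rm m}$. Hence $\Sigma_{\rm a}=-\Psi(1)=0$ and $\Psi'(1)<0$, so $\Psi>0$ just below $q=1$. By Theorem 1(b), a window around the point is empty with probability at least $1-e^{-cN}$. Scaling the point slightly toward the origin shows that the window contains an open set of saddle parameters with $\Sigma_{\rm a}>0$.

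For $f(q)=q^3+q^5$ we have $(f,f',f'',f''')=(2,8,26,66)$ and $L=\log\frac{13}4=1.17865\ldots$. This gives
$$
G_f=415104L-210816-199680L^2>0 .
$$

**Part (b).** By the proof of (a), the model $q^3+q^5$ has a triple $(E,\mu,q)$ with $|\mu|<\mu_{\rm m}$, $\Sigma_{\rm a}>0$, $q<1$ and $\Psi(q)>0$. The term $S^{-5/2}q^S$ vanishes with its first two derivatives as $S\to\infty$. These strict inequalities therefore persist for large $S$, and Theorem 1(b) applies. On the other hand $f'''\to\infty$, and
$$
G_f/f'''\to8\,(3736L-144-3328L^2)<0 .
$$

**Part (c).** Normalize so that $f'(q)=(1-w)q^2+wq^3$ with $0<w<1$. Put $a=\frac34-\frac35w$ and $\kappa=3-a$. If $\Sigma_{\rm a}>0$, then $K(1)<L$. By Theorem 1(a) it suffices to prove, for $0<q<1$,
$$
K(q)\le q^\kappa K(1),\qquad Lq^\kappa\le\Lambda(q). \tag{19}
$$

*The first inequality.* In the coordinates $\gamma_p(\alpha_0+\alpha_1p)$ for $p=3,4$, the matrix of $K(q)$ is
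$$
\mathsf K(q)=\operatorname{diag}(q^3,q^4)-nn^{\mathsf T}/B(q),
$$
where $n=(\sqrt{3(1-w)}\,q^2,\ 2\sqrt w\,q^3)$ and $B(q)=1+(3-2w)q+4wq^2$. The matrix $\mathsf K(1)$ is positive definite. With $\epsilon=1-q$ and $0\le z<1/\epsilon$, expansion gives
$$
\det\Big[\frac{q^3\mathsf K(1)}{1-z\epsilon}-\mathsf K(q)\Big]=\frac{q^6\epsilon^2\,\mathcal R(z)}{(1-z\epsilon)^2B(q)B(1)},
$$
$$
\mathcal R(z)=-3(1-w)+z\big[4-2w-(3-3w+2w^2)q\big]+z^2(4+2w)(1+wq)q .
$$
The function $\mathcal R$ increases for $z\ge0$. If $\mathcal R(z)>0$, no eigenvalue of $\mathsf K(q)$ relative to $\mathsf K(1)$ can therefore exceed $q^3/(1-z\epsilon)$.

That bound equals $q^\kappa$ at $z=(1-q^a)/\epsilon$. By Jensen's and Bernoulli's inequalities, this $z$ is at least $a/\nu$, where $\nu=1-(1-a)\epsilon/2$. Finally,
$$
\nu^2\mathcal R(a/\nu)=b_0\epsilon^2+2b_1\epsilon q+b_2q^2,
$$
with the following exact coefficients, in which $\bar w=1-w$:
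$$
\begin{aligned}
b_0&=\tfrac12(1+a)(0.375\,\bar w+0.3\,w^2),\\
b_1&=0.328125+0.290625\,w-1.42125\,w^2+1.2\,w^3-0.18\,w^4,\\
b_2&=w\,(0.27-0.345\,\bar w+3.72\,\bar w^2-0.72\,\bar w^3).
\end{aligned}
$$
All three are positive, since $b_1\ge0.32-1.14w^2+w^3>0$ and $b_2/w\ge0.27-0.345\bar w+3\bar w^2>0$.

*The second inequality.* Here $L=\log(2+w)$ and $\Lambda'(1)=3+w-3/(2+w)$. The function $\kappa L-\Lambda'(1)$ is convex in $w$. At $w=\frac13$ it exceeds $0.028$, and its slope lies in $(0,0.008)$. It is therefore positive on $[0,1]$, and by concavity of $\Lambda'(1)$ in $w$,
$$
\kappa L>\Lambda'(1)\ge\tfrac32(1+w).
$$

Write $\Lambda'(q)=q\,\psi(q)$ and $b=1+q+wq^2$. Then $\psi=(2w-1-wq)/b+2-2w+3wq$, and
$$
\psi''=\frac2{b^3}\Big\{-1+w\big[4-3q+w(9q-2-3q^2)+w^2q^2(6-q)\big]\Big\}\ge-\frac2{(1+q)^3}\ge-0.28\,q^{-1.15}.
$$
The last step holds because $2q^{1.15}/(1+q)^3$ is largest at $q=23/37$, where it is below $0.272$. Also
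$$
(-\kappa Lq^{\kappa-2})''\ge\tfrac32(1+w)\big(\tfrac14+\tfrac35w\big)\big(\tfrac34-\tfrac35w\big)q^{\kappa-4}\ge0.28\,q^{-1.15},
$$
because $\kappa\le2.85$ and the log-concave prefactor exceeds $0.28$ at $w=0$ and at $w=1$.

Thus $\psi-\kappa Lq^{\kappa-2}$ is convex. It is positive at $q=0$ and negative at $q=1$, so it changes sign exactly once. The function $\Lambda-Lq^\kappa$ therefore increases and then decreases. It vanishes at both ends of $[0,1]$, which proves (19). ∎
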